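# Complexity of Quantum Satisfiability with a Fixed Projector

Claude

*Autonomous unpublished manuscript*

**Abstract**

We show that quantum satisfiability has no dichotomy theorem, and no finite complexity classification at all, unless P = NP. We construct symmetric two-body projectors $\Pi_1,\Pi_2,\ldots$ on particles of one fixed dimension, such that every language in $\mathrm{QMA}_1$, and in particular every language in NP, is polynomial-time equivalent to the satisfiability problem of a single $\Pi_e$. Without the promise gap, the same family realizes every language in PSPACE. Counting its ground states realizes every function in #P, and indeed every function computable in polynomial space.

The same results hold for a single projector on a fixed number of qubits. Previously, quantum satisfiability problems were known to be complete for thirteen classes, and it was open whether a finite list could be exhaustive.

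## 1 Introduction

Unless P = NP, the class NP contains infinitely many polynomial-time degrees [21]. Constraint satisfaction problems (CSPs) occupy only two of them. This was proved by Schaefer for Boolean variables [24], by Hell and Nešetřil for one symmetric binary relation [17], and by Bulatov [7] and Zhuk [26] in the full generality conjectured by Feder and Vardi [12]. Counting solutions is likewise either in polynomial time or #P-hard [10, 6, 11]. Does a classification of this kind survive when the constraints are quantum? More than two cases are expected. The problem, raised by Meiburg [22] and by Rivera Cardoso, Meiburg and Nagaj [23], is to find all of them.

A *quantum constraint language* $\mathcal S$ in dimension $d$ is a finite set of orthogonal projectors with algebraic entries, each acting on some $(\mathbb C^d)^{\otimes k}$. An instance $I$ has $n$ particles of dimension $d$ and a list of constraints. Each constraint applies a projector of $\mathcal S$ to a tuple of distinct particles. Let $H_I$ be the sum of the constraints, $\lambda(H_I)$ its least eigenvalue, and $N(H_I)$ the dimension of its kernel. There are three problems:

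- $\mathsf{QSAT}(\mathcal S)$: given $I$ and an integer $q\ge1$ in unary, distinguish $\lambda(H_I)=0$ from $\lambda(H_I)\ge 1/q$.
- $\mathsf{ExactQSAT}(\mathcal S)$: given $I$, decide whether $\lambda(H_I)=0$.
- $\#\mathsf{QSAT}(\mathcal S)$: given $I$, compute $N(H_I)$.

Diagonal projectors give the classical CSP. Beyond that case, the following is known.

> **Bounded arity.** On qubits, satisfiability is in P for arity two [3] and $\mathrm{QMA}_1$-complete for arity three [14]. For *stoquastic* projectors, whose off-diagonal entries are real and nonpositive, it is MA-complete at arity six [4, 5].
>
> **Exact and counting problems.** Without a promise gap, the general problem is PSPACE-complete [13]. For two-qubit constraints, computing $N(H_I)$ is #P-complete [18].
>
> **Fixed languages.** Building on [22], Rivera Cardoso, Meiburg and Nagaj [23] found languages complete for coRP, $\mathrm{BQP}_1$, QCMA and six further classes, which brings the total to thirteen. For the different problem of estimating the ground energy of weighted two-qubit interactions, Cubitt and Montanaro [8] gave a complete classification into four cases. Hecker [16] showed that estimating the ground energy can be QMA-complete for one unweighted interaction.

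We prove that fixed languages realize every verification problem. A *verifier* $V$ is a uniform family of quantum circuits. It defines three problems, parallel to those above (see Section 2.2). $\mathsf{Gap}(V)$ and $\mathsf{Exact}(V)$ ask whether some witness is accepted with certainty, with and without a promise gap. $\#V$ asks for the dimension of the space of such witnesses. We write $\equiv_{\mathsf T}$ for polynomial-time Turing equivalence.

**Theorem 1** (main). *For every gate set $\mathcal G$ there are an integer $d$ and a computable sequence of projectors $\Pi_1,\Pi_2,\ldots$ on $\mathbb C^d\otimes\mathbb C^d$, each invariant under exchanging the two particles, with the following property. If the $e$-th Turing machine is a verifier $V$ over $\mathcal G$, then*
$$\mathsf{QSAT}(\Pi_e)\equiv_{\mathsf T}\mathsf{Gap}(V),\qquad \mathsf{ExactQSAT}(\Pi_e)\equiv_{\mathsf T}\mathsf{Exact}(V),\qquad \#\mathsf{QSAT}(\Pi_e)\equiv_{\mathsf T}\#V.$$
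*The same equivalences hold for a computable sequence of projectors on $k$ qubits, where $k$ depends only on $\mathcal G$. If the gates are permutation matrices, then all these projectors are stoquastic.*

An instance of $\mathsf{QSAT}(\Pi_e)$ is just an undirected graph, so this is the direct quantum counterpart of the setting of Hell and Nešetřil. Choosing verifiers gives the next theorem. Our polynomial-space functions take nonnegative integer values of polynomial length.

**Theorem 2.** *For every gate set $\mathcal G$, both sequences in Theorem 1 have the following properties.*

1. *Every language in $\mathrm{QMA}_1^{\mathcal G}$ is equivalent to some $\mathsf{QSAT}(\Pi_e)$. This includes every language in MA, and hence in NP.*
2. *Every language in PSPACE is equivalent to some $\mathsf{ExactQSAT}(\Pi_e)$.*
3. *Every polynomial-space function, and hence every function in #P, is equivalent to some $\#\mathsf{QSAT}(\Pi_e)$.*

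For example, one stoquastic projector gives a problem equivalent to integer factoring, and another gives a problem equivalent to graph isomorphism. These equivalences are unconditional, and they rule out a classification.

**Corollary 1.** *If $\mathrm P\ne\mathrm{NP}$, the problems $\mathsf{QSAT}(\Pi_e)$ have infinitely many polynomial-time degrees strictly between P and NP-complete. It is then also undecidable, given $\Pi_e$, whether $\mathsf{QSAT}(\Pi_e)$ is in polynomial time. If $\#\mathrm P\not\subseteq\mathrm{FP}$, some $\#\mathsf{QSAT}(\Pi_e)$ is neither in polynomial time nor #P-hard.*

**Proof Sketch**

Encoding $V$ in a Hamiltonian is routine. The difficulty is that the input graph is arbitrary. It may rewire the encoding, change the program, or omit some of the checks, and we must still compute the ground-state degeneracy using only an oracle for $V$. Classically, copying variables and rewiring constraints is what makes hardness reductions possible. Feder and Vardi [12] showed that adding inequality to their logic for CSP already yields all of NP, up to polynomial-time equivalence.

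Our control over the input comes from monogamy of entanglement, as in [22, 23]. Each edge demands a Bell pair between two designated qubits. A connected satisfiable graph is therefore a path or a cycle with some leaves attached. We spread each logical particle over a stretch of the path. A leaf then switches on one interaction between two neighboring logical particles, and its position determines which one. This reduces arbitrary graphs to labelled chains (Section 5).

On a chain we run a fixed universal machine, using history states [20] in one dimension [1] and a variant of the clock of Gottesman and Irani [15]. The clock needs both ends of the chain to get from the initial checks to the final check. If an end is missing, no history meets both kinds of check, and the degeneracy can be computed without the oracle. If both ends are present, a separate constraint containing the number $2^e$ forces the program to be $e$ (Section 4). Storing a program in matrix entries to keep the dimension fixed is an idea of Cubitt, Pérez-García and Wolf [9].

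Finally, we encode each particle in a block of qubits, so that overlapping blocks are unsatisfiable (Section 6). Encodings of this kind appear in [22, 23]. Ours also preserves stoquasticity.

## 2 Preliminaries

### 2.1 Notation

All operators act on finite-dimensional spaces. For a positive semidefinite $H$, we write $\lambda(H)$ for its least eigenvalue and $N(H)=\dim\ker H$. The *compression* of $H$ to a subspace with projector $P$ is $PHP$, viewed as an operator on that subspace. To *forbid* a vector or a subspace is to add the projector onto it. To *require* one is to forbid its orthogonal complement. We write $|\pm\rangle=(|0\rangle\pm|1\rangle)/\sqrt2$.

A reduction to a promise problem must be correct however the oracle answers queries that violate the promise.

### 2.2 Verifiers

A *gate set* $\mathcal G$ is a finite set of unitaries on qubits, with algebraic entries, that contains NOT, CNOT and Toffoli. Fix a standard enumeration of Turing machines.

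**Definition 1.** A *verifier* $V$ over $\mathcal G$ is a polynomial-time machine that maps each $x\in\{0,1\}^*$ to a circuit $V_x$ over $\mathcal G$. Every wire is a witness wire, a zero wire starting in $|0\rangle$, or a plus wire starting in $|+\rangle$. One wire is the output. It is measured in the basis $|\pm\rangle$, and the outcome $|-\rangle$ means rejection.

This format is taken from [4]. Let $R_x$ be the operator on the witness space for which $\langle\psi|R_x|\psi\rangle$ is the rejection probability. Put
$$\lambda_V(x)=\lambda(R_x),\qquad N_V(x)=N(R_x).$$
Given $x$ and $q$ in unary, $\mathsf{Gap}(V)$ asks to distinguish $\lambda_V(x)=0$ from $\lambda_V(x)\ge1/q$. $\mathsf{Exact}(V)$ asks whether $\lambda_V(x)=0$, and $\#V$ asks for $N_V(x)$.

A language is in $\mathrm{QMA}_1^{\mathcal G}$ if it has uniform circuits of this kind, with the output measured in the standard basis, such that members have a witness that is always accepted, while for non-members every witness is rejected with probability at least $1/2$.

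The following definition records what our algorithms compute.

**Definition 2.** Fix $V$. A *description* of a positive semidefinite $H$ is an integer $c\ge0$ and a list $X$ of strings such that
$$N(H)=c\prod_{x\in X}N_V(x),\qquad\text{and}\qquad \lambda(H)\le\sum_{x\in X}\lambda_V(x)\ \text{ if }c>0.$$

The pair $(N(H),\emptyset)$ is always a description. Descriptions of $H$ and $H'$ give one of $H\otimes 1+1\otimes H'$, by multiplying the integers and concatenating the lists.

### 2.3 The Compression Lemma

We use the following variant of the projection lemma of [19].

**Lemma 1** (The Compression Lemma). *Let $A$ and $B$ be positive semidefinite, with $\ker A\neq0$. Let $B'$ be the compression of $B$ to $\ker A$. Suppose that every nonzero eigenvalue of $A$ is at least $\gamma>0$, and let $\beta\ge\max(\gamma,\|B\|)$. Then*
$$N(A+B)=N(B')\qquad\text{and}\qquad \frac{\gamma}{5\beta}\,\lambda(B')\le\lambda(A+B)\le\lambda(B').$$

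*Proof.* Both kernels equal $\ker A\cap\ker B$. The upper bound follows by minimizing over $\ker A$.

For the lower bound, let $\psi=\psi_0+\psi_1$ be a unit vector with $\psi_0\in\ker A$ and $\psi_1\perp\ker A$. Put $E=\langle\psi|A+B|\psi\rangle$ and $\varepsilon=\lambda(B')\le\beta$. Then $\|\psi_1\|^2\le E/\gamma$, and
$$\sqrt\varepsilon\,\|\psi_0\|\le\|B^{1/2}\psi\|+\|B^{1/2}\psi_1\|\le 2\sqrt{E\beta/\gamma}.$$
Hence $\varepsilon=\varepsilon\|\psi_0\|^2+\varepsilon\|\psi_1\|^2\le5E\beta/\gamma$. $\square$

### 2.4 Chain Systems

**Definition 3.** A *chain system* is a list $h_1,\ldots,h_s$ of positive semidefinite operators on $\mathcal K\otimes\mathcal K$, with algebraic entries. A *chain instance* $C$ is a disjoint union of directed paths and directed cycles without loops, in which every edge is labelled by a subset of $\{1,\ldots,s\}$. Each site carries a copy of $\mathcal K$. The operator $H_C$ has a term $h_j$ on the ordered ends of an edge for every $j$ in its label.

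We allow the instance with no sites, for which $H_C$ is the zero operator on $\mathbb C$.

## 3 A Universal Family of Projectors

We derive Theorem 1 from three lemmas. The first is proved in Section 4.

**Lemma 2** (The Chain Lemma). *For every gate set $\mathcal G$ there is a computable sequence of chain systems, indexed by $e\ge1$, all with the same $\mathcal K$ and $s$. If the $e$-th machine is a verifier $V$ over $\mathcal G$, then the following can be done in polynomial time for the $e$-th system.*

1. *Given any chain instance $C$, compute a description of $H_C$.*
2. *Given $x$, compute a path instance $C$ and an integer $c\geq 1$ with $N(H_C)=c\,N_V(x)$ and $\lambda(H_C)\ge\lambda_V(x)/\mathrm{poly}(|x|)$.*

*The operators are stoquastic if the gates are permutation matrices.*

The second is proved in Section 5. For a symmetric two-body operator $h$ and a simple graph $G$, write $h(G)$ for the sum of $h$ over the edges of $G$.

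**Lemma 3** (The Graph Lemma). *From a chain system one can compute a symmetric positive semidefinite $h$ on $\mathbb C^d\otimes\mathbb C^d$, where $d$ depends only on $s$ and $\dim\mathcal K$, such that the following can be done in polynomial time.*

1. *Given a connected graph $G$ with at least one edge, compute a possibly empty list of chain instances $C_i$ and integers $a_i\ge1$ with*
$$N(h(G))=\sum_i a_i\,N(H_{C_i})\qquad\text{and}\qquad\lambda(h(G))\le\lambda(H_{C_i})\ \text{ for all } i.$$
2. *Given a path instance $C$ with $n$ sites, compute a tree $G$ of maximum degree three and an integer $a\ge1$ with $N(h(G))=a\,N(H_C)$ and $\lambda(h(G))\ge\min(1,\lambda(H_C))/\mathrm{poly}(n)$.*

*If the chain system is stoquastic, so is $h$.*

The third is proved in Section 6.

**Lemma 4** (The Qubit Lemma). *From a projector $\Pi$ on $\mathbb C^d\otimes\mathbb C^d$, with $d\geq 2$, one can compute a projector $\widehat\Pi$ on $k$ qubits, where $k$ depends only on $d$. Each of the three problems for $\widehat\Pi$ is equivalent to the same problem for $\Pi$. If $\Pi$ is stoquastic, so is $\widehat\Pi$.*

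Apply Lemma 3 to the $e$-th system of Lemma 2, and let $\Pi_e$ be the projector onto $(\ker h)^\perp$. It is symmetric, has algebraic entries, and is computable from $e$. If $h$ is stoquastic, then $\exp(-th)$ has nonnegative entries for $t\ge0$. So does its limit $1-\Pi_e$ as $t\to\infty$, and thus $\Pi_e$ is stoquastic.

Now fix a verifier $V$ with index $e$, and an integer $\kappa$ with
$$h\le\kappa\,\Pi_e\qquad\text{and}\qquad \Pi_e\le\kappa\,h.$$

### 3.1 Hardness Part

Given $x$, apply part 2 of Lemma 2 and then part 2 of Lemma 3. We obtain a tree $G$ and a positive integer $ac$ with
$$N(\Pi_e(G))=ac\cdot N_V(x)\qquad\text{and}\qquad\lambda(\Pi_e(G))\ge\lambda_V(x)/p(|x|),$$
for a fixed polynomial $p$. This reduces $\#V$ to $\#\mathsf{QSAT}(\Pi_e)$ and $\mathsf{Exact}(V)$ to $\mathsf{ExactQSAT}(\Pi_e)$. The map $(x,q)\mapsto(G,q\,p(|x|))$ reduces $\mathsf{Gap}(V)$ to $\mathsf{QSAT}(\Pi_e)$.

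### 3.2 Algorithmic Part

Let $I$ be an instance with $M\ge1$ constraints, and let $G$ be its underlying simple graph. Then $H_I$ and $h(G)$ have the same kernel, and $H_I\le\kappa M\,h(G)$.

Let $n_0$ be the number of isolated vertices. For every other component $\Gamma$, compute the list $(a_{\Gamma,i},C_{\Gamma,i})$ of Lemma 3. Then use Lemma 2 to compute a description $(c_{\Gamma,i},X_{\Gamma,i})$ for each $C_{\Gamma,i}$. We have
$$N(H_I)=d^{\,n_0}\prod_\Gamma\ \sum_i a_{\Gamma,i}\,c_{\Gamma,i}\prod_{x\in X_{\Gamma,i}}N_V(x).\tag{1}$$
This reduces $\#\mathsf{QSAT}(\Pi_e)$ to $\#V$. Since all terms are nonnegative, it also reduces $\mathsf{ExactQSAT}(\Pi_e)$ to $\mathsf{Exact}(V)$.

For the promise problem, let $q$ be the given parameter and let $\ell$ exceed the total number of strings in the lists. Query $\mathsf{Gap}(V)$ on each string with parameter $\kappa M\ell q$. Accept if every $\Gamma$ has an index $i$ such that $c_{\Gamma,i}>0$ and all queries from $X_{\Gamma,i}$ are answered yes.

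If $\lambda(H_I)=0$, then we accept by (1). Conversely, suppose that we accept. A yes answer implies $\lambda_V(x)<1/(\kappa M\ell q)$, even if the query violates the promise. For the chosen indices $i$, we therefore get
$$\lambda(H_I)\le\kappa M\sum_\Gamma\ \sum_{x\in X_{\Gamma,i}}\lambda_V(x)<\frac1q .$$
So we never accept a no-instance. Together with Lemma 4, this proves Theorem 1.

## 4 The Chain System

This section proves Lemma 2. Each site has four registers: a *letter*, a *key* qubit, a *clock*, and *data*.

### 4.1 Words

The letters are $\vdash,\ \ast,\ 0,\ 1,\ \square,\ \dashv$. A word is *complete* if it has the form
$$\vdash\ast^{\,j}\,x\,\square^{\,t}\dashv,\qquad j,t\ge1,\quad x\in\{0,1\}^*.\tag{2}$$
A pair $ab$ of letters is *legal* if it occurs consecutively in a complete word. For each legal pair, the chain system has one operator
$$h_{ab}=\big(1-|ab\rangle\langle ab|\big)+K_{ab}+W_{ab}.$$
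The first term acts on the two letters, $K_{ab}$ on the two keys, and $W_{ab}$ on the clocks and data. The last two are defined below.

Given a chain instance, delete the edges with empty labels. It suffices to describe each remaining component. An isolated site has the description $(\dim\mathcal K,\emptyset)$. If the labels require two different letters at one site, we use $(0,\emptyset)$.

In all other cases, the component spells a linear or cyclic word $w=w_1\cdots w_n$ with $n\ge2$, whose consecutive pairs are legal. The letter $\vdash$ can occur only at the start of a linear word, and $\dashv$ only at its end. If both occur, then $w$ is complete. The terms on the letters have a one-dimensional kernel. So it remains to analyze the sums $K_w$ and $W_w$ of the other terms, which act on separate registers.

### 4.2 The Key

The operator $K_{ab}$ is the sum of the following terms.

- If $b=\ast$, forbid $|01\rangle-2|10\rangle$.
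- If $a={\vdash}$, require $|0\rangle+|1\rangle$ on the left qubit.
- If $a=\ast$ and $b\ne\ast$, require $|0\rangle+2^e|1\rangle$ on the left qubit.

This is the only part of the construction that depends on $e$.

**Lemma 5.** *$N(K_w)$ is computable in polynomial time. For the complete word (2), it is positive if and only if $j=e$.*

*Proof.* Let $w$ be linear. The letters $\vdash$ and $\ast$ form a prefix, say of length $p$, and the other $n-p$ qubits are free. On the prefix, the terms of the first kind say exactly that the amplitudes have the form
$$\psi(z)=c_{|z|}\cdot2^{\sum_i i z_i},\qquad z\in\{0,1\}^p,$$
where $|z|$ is the Hamming weight. This space has dimension $p+1$.

The second term, if present, says that $c_{i+1}=2^{-1}c_i$ for all $i<p$. The third, if present, says that $c_{i+1}=2^{e-p}c_i$ for all $i<p$. Either one alone leaves dimension one. Together they leave dimension one if $p=e+1$, and zero otherwise.

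A cyclic word either contains no $\ast$, in which case $K_w=0$, or consists only of $\ast$. In the latter case, the closing edge forces $c_i=0$ for $0<i<n$, so $N(K_w)=2$. $\square$

### 4.3 The Machine

We use a deterministic Turing machine $\mathsf U$, with one tape that is infinite to the right, which also operates on qubits. Each tape cell holds a symbol and three qubits: a witness qubit, a zero qubit and a plus qubit. The *processor* holds the state of $\mathsf U$, an output qubit, and as many further qubits as the largest arity in $\mathcal G$.

During a transition, $\mathsf U$ may swap a qubit of the scanned cell with one of the processor, or apply a gate of $\mathcal G$ inside the processor. Transitions depend only on the state and the scanned symbol. We include in the state the direction in which the head is about to move. This direction is "stay" in the initial and halting states, and the machine idles once it halts.

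On the tape $\vdash\ast^{\,e}x\,\square\,\square\cdots$, the machine first simulates the $e$-th Turing machine on $x$ to obtain $V_x$. It identifies wire $i$ with the qubit of the appropriate kind in cell $i$, and visits all these cells. It executes each gate by swapping its qubits into the processor, applying the gate, and swapping them back. In its halting transition, it swaps the output wire with the output qubit. No earlier transition touches that qubit, and the head never leaves the tape.

The machine $\mathsf U$ depends only on $\mathcal G$. For a fixed verifier, its running time $\tau(x)$ is polynomial, and can be found by simulating the classical part.

The data register of a site consists of a processor, a tape cell and a *log cell*. A log cell is empty or holds a pair (state, symbol); it makes the machine reversible, as in [2]. For a letter $a$, let $\mathcal J_a$ be the subspace of the data register in which:

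- the processor is in the initial state, with all its qubits in $|+\rangle$;
- the log cell is empty and the tape symbol is $a$;
- the zero qubit is $|0\rangle$ and the plus qubit is $|+\rangle$.

Only the witness qubit is free, so $\dim\mathcal J_a=2$. We define three unitaries on data registers.

- $U_{\rm step}$ acts on one site. For a transition $(u,a)\mapsto(u',a')$ of state and symbol, it sends $(u,a,\text{empty})$ to $(u',a',(u,a))$ and applies the qubit operation of that transition. This map on classical values is injective. We extend it to a permutation, acting trivially on the qubits for the remaining values.
- $U_\rightarrow$ acts on two sites. It swaps their tape cells if the left processor has direction "right". It then swaps their processors and swaps their log cells.
- $U_\leftarrow$ acts on two sites. It swaps their tape cells if the right processor has direction "left". It then swaps their processors.

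A *right sweep* applies $U_\rightarrow$ to $(1,2),\ldots,(n-1,n)$ in this order. A *left sweep* applies $U_\leftarrow$ to the same pairs in the opposite order. A *round* consists of a right sweep, a left sweep, and $U_{\rm step}$ on site $1$. Let $U$ consist of $n-1$ rounds followed by a right sweep. Let $P_{\rm out}$ be $|-\rangle\langle-|$ on the output qubit at site $n$.

**Lemma 6.** *Let $w={\vdash}\ast^{\,e}x\,\square^{\,t}{\dashv}$ have length $n$. The compression of $U^\dagger P_{\rm out}U$ to $\bigotimes_i\mathcal J_{w_i}$ is $R_x\otimes1$ if $n>\tau(x)$, and is $0$ otherwise. Here the identity acts on the witness qubits that $V_x$ does not use.*

*Proof.* Call the processor that starts at site $1$ active. A right sweep carries it to site $n$, and a left sweep carries it back. It controls every swap of tape cells along the way.

If its direction is "right", the two sweeps rotate the tape so that the next cell comes to site $1$. If its direction is "left", the previous cell comes to site $1$. Otherwise the tape is unchanged. Every right sweep also rotates the log, so the $n-1$ applications of $U_{\rm step}$ meet distinct empty log cells.

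Step $i$ of $\mathsf U$ scans one of the first $i$ cells. Hence neither the letter $\dashv$ nor the cyclic closure of the tape affects the first $n-1$ steps. So $U$ performs these steps and then brings the active processor to site $n$. If $\mathsf U$ has halted, its output qubit holds the output wire of $V_x$. If not, that qubit is still $|+\rangle$. $\square$

### 4.4 The Clock

The clock symbols are $\circ$, $\Leftarrow$, and the pairs
$$(u,v)\in\{\triangleleft,\rightarrow,\leftarrow,\triangleright\}\times\{\mathsf l,\bullet,\mathsf r\}\quad\text{other than }(\leftarrow,\bullet).$$
The arrow makes the sweeps, and the marker $\bullet$ counts the rounds. The following adjacent symbols are allowed:

- $\circ\,\circ$, $\ \circ\Leftarrow$, and $\Leftarrow(\triangleright,\mathsf r)$;
- $(u,v)(u',v')$, where $uu'\in\{\triangleleft\triangleleft,\ \triangleleft{\rightarrow},\ \triangleleft{\leftarrow},\ {\rightarrow}\triangleright,\ {\leftarrow}\triangleright,\ \triangleright\triangleright\}$ and $vv'\in\{\mathsf{ll},\ \mathsf l\bullet,\ \bullet\mathsf r,\ \mathsf{rr}\}$.

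At a site with letter $\vdash$, we disallow the pairs with $u=\triangleright$ or $v=\mathsf r$. At a site with letter $\dashv$, we disallow $\circ$ and the pairs with $u=\triangleleft$ or $v=\mathsf l$. A clock string on $w$ is *valid* if it obeys all these conditions.

The clock moves by the following rules. Each has a unitary on the data of the same sites.

| Rule | Site | Clock transition | Unitary |
|---|---|---|---|
| 1 | any edge | $\circ\Leftarrow\ \mapsto\ \Leftarrow(\triangleright,\mathsf r)$ | $1$ |
| 2 | $\vdash$ | $\Leftarrow\ \mapsto\ (\rightarrow,\bullet)$ | $1$ |
| 3 | any edge | $(\rightarrow,v)(\triangleright,v')\mapsto(\triangleleft,v)(\rightarrow,v')$ | $U_\rightarrow$ |
| 4 | $\dashv$ | $(\rightarrow,\mathsf r)\mapsto(\leftarrow,\mathsf r)$ | $1$ |
| 5 | any edge | $(\triangleleft,v)(\leftarrow,v)\mapsto(\leftarrow,v)(\triangleright,v)$, for $v\in\{\mathsf l,\mathsf r\}$ | $U_\leftarrow$ |
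| 6 | any edge | $(\triangleleft,\bullet)(\leftarrow,\mathsf r)\mapsto(\leftarrow,\mathsf l)(\triangleright,\bullet)$ | $U_\leftarrow$ |
| 7 | $\vdash$ | $(\leftarrow,\mathsf l)\mapsto(\rightarrow,\mathsf l)$ | $U_{\rm step}$ |

The operator $W_{ab}$ has the following terms on its two sites.

- It forbids the clock configurations that are not allowed.
- For each applicable rule $\alpha\mapsto\alpha'$ with unitary $Q$, it has the term
$$|\alpha\rangle\langle\alpha|\otimes1+|\alpha'\rangle\langle\alpha'|\otimes1-|\alpha'\rangle\langle\alpha|\otimes Q-|\alpha\rangle\langle\alpha'|\otimes Q^\dagger .$$
- *Initial checks.* On each site, with letter $c$, it has $|{\Leftarrow}\rangle\langle{\Leftarrow}|\otimes(1-P_c)$, where $P_c$ projects onto $\mathcal J_c$.
- *Final check.* If $b={\dashv}$, it forbids the clock symbol $(\rightarrow,\bullet)$ together with the output qubit $|-\rangle$ on the right site.

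If the gates are permutation matrices, then all the terms of $h_{ab}$ are stoquastic.

**Lemma 7.** *There are $O(n^2)$ valid strings on $w$, and they can be listed in polynomial time. The rules preserve validity in both directions, and divide the valid strings into disjoint directed paths. If $w$ is complete, there is a single path. It has $2n^2$ strings, and the product of its unitaries is $U$.*

*Proof.* On a linear word, a valid string is either a substring of $\circ\cdots\circ\Leftarrow(\triangleright,\mathsf r)\cdots(\triangleright,\mathsf r)$, or a string of pairs. In the latter case, its first track is a substring of $\triangleleft\cdots\triangleleft\,u\,\triangleright\cdots\triangleright$ with $u$ an arrow, and its second track is a substring of $\mathsf l\cdots\mathsf l\bullet\mathsf r\cdots\mathsf r$. This gives the bound and the listing. On a cyclic word, valid strings are constant and contain no arrow, so no rule applies in either direction.

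The two sides of each rule permit the same neighboring symbols and the same end letters. So validity is preserved. A valid string has at most one arrow, and by the table at most one rule applies forwards and at most one backwards. Rules 1 and 2 cannot lie on a cycle. Any other cycle would have to include a full left sweep from $\dashv$ to $\vdash$. Such a sweep advances the marker by Rule 6, and no rule moves the marker back. Hence the strings form paths.

Let $w$ be complete. There are $n$ valid strings with $\Leftarrow$. Every other valid string has exactly one arrow and one marker, which gives $n^2$ strings with $\rightarrow$ and $n(n-1)$ with $\leftarrow$. Start with $\Leftarrow$ at site $n$. It moves to site $1$ and creates the marker there. Each round then advances the marker by one site. After $n-1$ rounds and a right sweep, the path ends with $(\rightarrow,\bullet)$ at site $n$. It has $n+(n-1)(2n)+n=2n^2$ strings, so it contains them all. $\square$

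### 4.5 Proof of Lemma 2

Write $W_w=A+B$, where $B$ is the sum of the checks. The span of the valid strings is invariant, and $A\ge1$ on its orthogonal complement.

Consider a path $\sigma_1,\ldots,\sigma_T$ of valid strings. Let $Q_t$ be the product of the unitaries from $\sigma_1$ to $\sigma_t$. Conjugation by $\sum_t|\sigma_t\rangle\langle\sigma_t|\otimes Q_t$ turns $A$ on this path into the Laplacian of a path graph, tensored with the identity. Its nonzero eigenvalues are at least $2-2\cos(\pi/T)\ge T^{-2}$. Its kernel consists of the history states
$$T^{-1/2}\sum_t|\sigma_t\rangle\otimes Q_t\phi,\tag{3}$$
where $\phi$ is any state of the data.

*Incomplete words.* Initial checks act only on strings that contain $\Leftarrow$. These strings form an initial segment of their path, on which $Q_t=1$. The final check acts on at most one valid string, and requires the letter $\dashv$. If that letter is present, then $\vdash$ is absent and Rule 2 is unavailable. So no path meets both kinds of check.

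Let $D$ be the dimension of one data register. A path with the final check contributes $D^n/2$ to $N(W_w)$. Any other path contributes $2^iD^{n-i}$, where $i$ is the number of its strings that contain $\Leftarrow$. By Lemmas 5 and 7, we can compute the description $(N(K_w)N(W_w),\emptyset)$.

*Complete words.* If $j\ne e$ in (2), then $(0,\emptyset)$ is a description by Lemma 5. Let $j=e$ and $T=2n^2$. Under the identification (3), the compression of $B$ to $\ker A$ is
$$T^{-1}\big(B_{\rm in}+U^\dagger P_{\rm out}U\big).$$
Here $B_{\rm in}$ is a sum of commuting projectors with kernel $\bigotimes_i\mathcal J_{w_i}$. Apply Lemma 1 to $A+B$, with $\gamma=T^{-2}$ and $\beta=2n$. Apply it again to $B_{\rm in}+U^\dagger P_{\rm out}U$, with $\gamma=\beta=1$, and use Lemma 6.

If $n\le\tau(x)$, this gives $N(W_w)=2^n$, and $(2^nN(K_w),\emptyset)$ is a description. If $n>\tau(x)$ and $V_x$ has $\mu$ witness wires, it gives
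$$N(W_w)=2^{n-\mu}N_V(x),\qquad \frac{\lambda_V(x)}{50\,n\,T^3}\le\lambda(W_w)\le\lambda_V(x).\tag{4}$$
Then $(2^{n-\mu}N(K_w),(x))$ is a description. This proves part 1.

For part 2, take the path that spells $\vdash\ast^{\,e}x\,\square^{\,\tau(x)}\dashv$, and use (4) and Lemma 5. $\square$

## 5 From Chains to Graphs

This section proves Lemma 3. Let $h_1,\ldots,h_s$ act on $\mathcal K\otimes\mathcal K$.

### 5.1 The Interaction

Put $m=3s+10$, and call the elements of $\mathbb Z_m$ *colors*. Let
$$F=\{2,3,5\},\qquad t_j=3j+5\quad(1\le j\le s),\qquad\Lambda=F\cup\{t_1,\ldots,t_s\}.$$
In $\Lambda$, the only pair at cyclic distance one is $\{2,3\}$, and the only pair at distance two is $\{3,5\}$. Therefore
$$\text{if a map } z\mapsto\pm z+c\ \text{ sends } F \text{ into } \Lambda, \text{ then it is the identity.}\tag{5}$$

The space $\mathbb C^d$ of a vertex is a direct sum over $m+1$ *types*: the colors, and the type *leaf*. A leaf has one qubit, its *port*. A colored vertex has three port qubits, called back, forward and side. It also has two registers $X$ and $Y$, each with space $\mathcal K\oplus\mathrm{span}\{|\mathsf a\rangle,|\mathsf z\rangle\}$.

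A *Bell term* on two ports requires $|00\rangle+|11\rangle$. A *link* from one register to another requires the span of
$$|\mathsf{aa}\rangle,\quad|\mathsf a\xi\rangle,\quad|\xi\mathsf z\rangle,\quad|\mathsf{zz}\rangle\qquad(\xi\in\mathcal K),$$
and forbids the span of the vectors $|\xi\mathsf z\rangle-|\mathsf a\xi\rangle$.

The operator $h$ on an edge $uv$ preserves both types. It is defined as follows, and symmetrically with $u$ and $v$ exchanged.

1. *$u$ has color $c$ and $v$ has color $c+1$.* There is a Bell term on the forward port of $u$ and the back port of $v$. If $c\ne m-1$, there are links from $X_u$ to $X_v$ and from $Y_u$ to $Y_v$. If $c=m-1$, there is one link, from $Y_u$ to $X_v$. In addition, we forbid $Y_u=\mathsf z$ if $c=0$, and we forbid $X_v=\mathsf a$ if $c=m-2$.
2. *$u$ has a color $c\in\Lambda$ and $v$ is a leaf.* There is a Bell term on the side port of $u$ and the port of $v$. If $c=t_j$, there is also a *leaf term*: the operator $h_j$ on $(X_u,Y_u)$, extended by zero outside $\mathcal K\otimes\mathcal K$.
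3. *Any other pair of types.* Here $h$ is the identity.

All terms other than the leaf terms are stoquastic. So $h$ is stoquastic when the $h_j$ are.

### 5.2 Proper Typings

The operator $h(G)$ is a direct sum over the assignments of types to vertices. Call such a typing *proper* if every edge falls under case 1 or 2, and no port is used by two edges.

**Lemma 8.** *On an improper typing, $h(G)\ge1/2$. Suppose that $G$ is connected and has an edge. In a proper typing, the colored vertices form a directed path or cycle along which the color increases by one, and every other vertex is attached to it by a single edge. The proper typings can be listed in polynomial time.*

*Proof.* An edge under case 3 contributes the identity. Suppose instead that two edges use the same port. Their other ports are distinct, because $G$ is simple. The projectors $P$ and $Q$ onto the two Bell states satisfy $PQP=P/4$. Hence $\|P+Q\|\le1+\|PQ\|=3/2$, and $(1-P)+(1-Q)\ge1/2$.

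In a proper typing, a vertex of type leaf has exactly one neighbor, and that neighbor is colored. So the colored vertices induce a connected graph. Each has at most one neighbor of the next color and at most one of the previous color. This gives the stated shape, and we call the path or cycle the *spine*.

It follows that $G$ is a tree or has exactly one cycle. In the first case, the typing is determined by the first and last vertices of the spine and one color. In the second, it is determined by an orientation of the cycle and one color. We test all these candidates. $\square$

Fix a proper typing. The links divide the registers of the spine into directed paths, which we call *lanes*. A *full* lane passes through $Y$ registers of colors $0,\ldots,m-1$ and then through $X$ registers of colors $0,\ldots,m-1$. Every other lane is shorter and contains a register at an end of the spine. There are at most four such lanes.

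On a lane $L$, the common kernel of the links is the direct sum of the two *empty* states $|\mathsf a\cdots\mathsf a\rangle$ and $|\mathsf z\cdots\mathsf z\rangle$ and the *occupied* states
$$|L|^{-1/2}\sum_{i=1}^{|L|}|\mathsf a^{\,i-1}\,\xi\,\mathsf z^{\,|L|-i}\rangle,\qquad\xi\in\mathcal K.\tag{6}$$
We identify the occupied states with $\mathcal K$. The two additional penalties in case 1 act on the first or last register of a lane. Each removes one empty state and nothing else. In particular, a full lane is always occupied.

### 5.3 Proof of Lemma 3

On a proper typing, write $h(G)=A+B$, where $B$ is the sum of the leaf terms. The operator $A$ is a sum of operators on disjoint sets of registers, one for each lane and each pair of ports. These operators come from a fixed finite list. So the nonzero eigenvalues of $A$ are at least a constant $\gamma>0$.

Choose for each lane either its occupied states or one of its permitted empty states. There are at most $3^4$ choices, and they split $\ker A$ into orthogonal summands. Each summand is a tensor product of one copy of $\mathcal K$ for each occupied lane and a factor $\mathbb C^{a}$ from the unused ports, where $a$ is a known power of two.

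Consider a leaf term $h_j$ at a vertex $u$, and let $L\ni X_u$ and $L'\ni Y_u$ be the two lanes. The term annihilates the summand if either lane is empty. It also does so if $L=L'$, since a lane holds only one particle. Otherwise, by (6), its compression is
$$\frac{h_j}{|L|\,|L'|}\qquad\text{on the particles of } L \text{ and } L'.$$

Define a chain instance $C$ whose sites are the occupied lanes. For every leaf term of this last kind, put $j$ in the label of an edge from $L$ to $L'$. The $X$ registers of a lane share their vertices with only one lane, and so do its $Y$ registers. Hence $C$ is indeed a union of directed paths and cycles. The compression $B'$ of $B$ to $\ker A$ preserves each summand, and on the summand it satisfies
$$(2m)^{-2}\,H_C\otimes1_a\ \le\ B'\ \le\ H_C\otimes1_a.\tag{7}$$
Listing $(a,C)$ over all proper typings and all summands proves part 1, by Lemmas 1 and 8.

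For part 2, let $C$ be a path with sites $1,\ldots,n$. Start with a path of $(n+1)m$ vertices, divided into blocks $0,\ldots,n$. The intended colors in each block are $0,\ldots,m-1$. In block $0$, attach a pendant vertex at each color in $F$. In block $i$, for $1\le i<n$, attach a pendant vertex at color $t_j$ for each $j$ in the label of the edge $(i,i+1)$. Let $G$ be the resulting tree.

The intended typing is the only proper one. The interior vertices of the path have degree at least two, so they are colored. Their colors differ from the intended ones by a map $z\mapsto\pm z+c$. A vertex of degree three must have its color in $\Lambda$, and its pendant neighbor must have type leaf. By (5), the map is the identity. The two ends of the path are then adjacent to colors $1$ and $m-2$, which are not in $\Lambda$. So they too have their intended colors.

This typing has $n$ full lanes, and their leaf terms reproduce $C$. It has two other lanes. These meet no leaf term and contribute a known positive factor to the dimension. The claim now follows from (7), Lemma 8, and Lemma 1 with $\beta=O(n)$. $\square$

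## 6 From Qudits to Qubits

This section proves Lemma 4. Put $r=8\lceil\log_2d\rceil$. Repeating every binary digit eight times gives $d$ subsets $y_1,\ldots,y_d$ of $\{1,\ldots,r\}$. They have even size, and any two differ in at least eight elements.

A *block* is an ordered tuple of distinct qubits, indexed by the edges of the complete graph $K_r$. A basis state of a block is a set $z$ of edges. Let $\partial z$ be the set of vertices of odd degree in $z$. Assign a distinct prime $p_f$ to each edge $f$, and define an isometry $E$ from $\mathbb C^d$ to a block by
$$E|i\rangle\ \propto\sum_{z:\ \partial z=y_i}\Big(\prod_{f\in z}p_f\Big)|z\rangle .$$
These sums are nonempty and have disjoint supports. Call the image of $E$ the *code*.

**Lemma 9.** *If two different blocks share a qubit, then no nonzero state lies in the code on both.*

*Proof.* Suppose that $\psi\ne0$ lies in the code on blocks $\mathbf b$ and $\mathbf b'$ that share a qubit. Fix a basis state in the support of $\psi$. Flipping the three qubits of a triangle $\Delta$ of $\mathbf b$ multiplies its amplitude by $\prod_{f\in\Delta}p_f^{\pm1}$. In particular, the new basis state is also in the support.

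Suppose that $\Delta$ contains a qubit of $\mathbf b'$. Seen from $\mathbf b'$, the flip changes between one and three edges, so it changes $\partial z$ in at most six vertices. Both values of $\partial z$ are among the $y_i$, so they are equal. A nonempty set of at most three edges with all degrees even is a triangle. Hence the three qubits of $\Delta$ also form a triangle of $\mathbf b'$.

We can now compute the ratio of amplitudes in either block. By unique factorization, the two blocks assign the same set of three primes to these qubits.

Any two triangles of $K_r$ are joined by a sequence of triangles in which consecutive ones share an edge. So the conclusion holds for every triangle of $\mathbf b$. Each edge is the intersection of two triangles. Therefore each qubit receives the same prime in both blocks, and $\mathbf b=\mathbf b'$. $\square$

*Proof of Lemma 4.* On two blocks, put
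$$\widehat\Pi=1-(E\otimes E)(1-\Pi)(E\otimes E)^\dagger .$$
This is a projector on $k=r(r-1)$ qubits. Since $E$ has nonnegative entries, it is stoquastic when $\Pi$ is.

Let $\widehat I$ be an instance for $\widehat\Pi$. If two different blocks in it overlap, then it is unsatisfiable by Lemma 9. Otherwise, its blocks are the particles of an instance $I$ for $\Pi$, and some number $f$ of qubits is unused.

The operator $H_{\widehat I}$ commutes with the projector onto the code on each block. Where all blocks lie in the code, it acts as $H_I\otimes 1$. Elsewhere it is at least $1$. Thus
$$N(H_{\widehat I})=2^fN(H_I),\qquad\min(1,\lambda(H_I))\le\lambda(H_{\widehat I})\le\lambda(H_I).$$
Every instance for $\Pi$ arises in this way once its isolated particles are removed. The three equivalences follow. $\square$

## 7 Proofs of Theorem 2 and Corollary 1

We use Bennett's reversible simulation [2]: if $g$ is computable in polynomial time, then $(v,u)\mapsto(v,u\oplus g(v))$ has uniform polynomial-size circuits of NOT, CNOT and Toffoli gates, whose zero ancillas are returned to zero. If $g$ is an involution, it can be computed in place by
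$$(v,0)\mapsto(v,g(v))\mapsto(g(v),v)\mapsto(g(v),0).$$

The next lemma is a counting form of the PSPACE-hardness of gapless verification [13]. As in [5], the accepted states correspond to connected components without bad vertices.

**Lemma 10.** *For every polynomial-space function $f$ there is a verifier $V$, using only NOT, CNOT and Toffoli, with $N_V=f$.*

*Proof.* Let $f(x)<2^p$, where $p$ is polynomial in $|x|$. Take a deterministic one-tape machine that, on input $(x,y)$ with $0\le y<2^p$, uses polynomially many cells and halts within $T=2^{\mathrm{poly}(|x|)}$ steps. We may assume that it ends in one fixed configuration $c^*$ if and only if $y\ge f(x)$.

Let $\nu$ be the successor map on all configurations within this space bound. Halting configurations, and those that would leave the bound, are fixed by $\nu$. Every configuration has a bounded number of preimages, and these can be listed in polynomial time.

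Form a graph with vertices $(y,t,c)$, where $0\le t\le T$. For $t<T$, join $(y,t,c)$ to $(y,t+1,\nu(c))$. Each component contains exactly one vertex with $t=T$. Call a vertex *bad* if $t=T$ and $c\ne c^*$, or if $t=0$ and $c$ is the initial configuration for $(x,y)$. The components without bad vertices are those of $(y,T,c^*)$ with $y<f(x)$. There are exactly $f(x)$ of them. Encode the vertices by bit strings of polynomial length, and treat unused strings as isolated bad vertices.

Color each edge by the parity of $t$ and by the rank of $c$ among the preimages of $\nu(c)$. Each color class is a matching, so it defines a polynomial-time involution of the vertices. Let these involutions act on pairs $(v,z)$, where $z$ is one extra bit that they leave unchanged. Add the involution that flips $z$ when $v$ is bad. Pad this list $(g_j)$ with identities until its length is a power of two.

The verifier has witness wires for $v$, a zero wire for $z$, and plus wires for $j$ and for the output bit. When the output bit is $1$, it applies $g_j$ to $(v,z)$. This whole operation is a polynomial-time involution. For a witness $\psi$ and $\phi=\psi\otimes|0\rangle$, the rejection probability is the average over $j$ of $\|g_j\phi-\phi\|^2/4$. It vanishes exactly when $\psi$ is constant on components and zero on bad vertices. Hence $N_V(x)=f(x)$. $\square$

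*Proof of Theorem 2.* Part 3 follows from Theorem 1 and Lemma 10. So does part 2, with $f$ the characteristic function of the language.

For part 1, take circuits for $L\in\mathrm{QMA}_1^{\mathcal G}$. Add a plus wire $c$ and a zero wire $z$. At the end, flip $z$ if $c=1$ and the original output says "reject", and make $c$ the new output. This gives a verifier $V$ whose rejection probability is half the original one. Thus $\lambda_V(x)=0$ for $x\in L$, and $\lambda_V(x)\ge1/4$ otherwise. So $\mathsf{Gap}(V)\equiv_{\mathsf T}L$, and Theorem 1 applies.

Every language in MA has a protocol with perfect completeness [25]. Run it reversibly, with plus wires as coins. The rejection operator is then diagonal, so quantum witnesses give no advantage. Hence $\mathrm{MA}\subseteq\mathrm{QMA}_1^{\mathcal G}$ for every $\mathcal G$. $\square$

*Proof of Corollary 1.* Ladner's theorem [21] states that, for every decidable $B\notin\mathrm P$, there is a language $A\notin\mathrm P$ that many-one reduces to $B$, while $B$ does not Turing reduce to $A$. Iterating it from SAT gives infinitely many intermediate degrees in NP, and part 1 of Theorem 2 realizes them.

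For the counting statement, apply Ladner's theorem to a PP-complete language $B$. This language is Turing equivalent to #SAT. Then apply part 3 of Theorem 2 to the characteristic function of $A$.

Finally, for a Turing machine $M$, let $L_M$ be the set of satisfiable formulas $x$ such that $M$ halts on empty input within $|x|$ steps. From $M$ we can compute the index $e$ of a verifier for $L_M$, and hence $\Pi_e$. If $M$ never halts, then $L_M$ is empty. If it halts, then $L_M$ differs from SAT on finitely many inputs. So, if $\mathrm P\ne\mathrm{NP}$, the problem $\mathsf{QSAT}(\Pi_e)$ is in polynomial time exactly when $M$ never halts. $\square$

## 8 Conclusions

A single symmetric two-body projector in a fixed dimension can have the complexity of any verification problem, and the same holds for a single qubit projector of fixed arity. Thus, unless the corresponding complexity classes collapse, the classical dichotomies for deciding and counting have no analogue for quantum constraints, even stoquastic ones.

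We have not tried to make $d$ or $k$ small. Two-qubit constraints are always decidable in polynomial time [3], so the behavior must change somewhere. Is there a finite classification for three-qubit projectors, or for two-body projectors on qutrits?
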